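\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{rtheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\def\PG{\mathrm{PG}}\def\GL{\mathrm{GL}}\def\Fun{\mathrm{Fun}}
\def\acl{\mathrm{acl}}\def\Iso{\mathrm{Iso}}\def\Hom{\mathrm{Hom}}
\def\K{\mathcal{K}}\def\E{\mathcal{E}}\def\R{\mathcal{R}}
\def\FF{\mathcal{F}}\def\F{\mathbb{F}}\def\Ex{\mathbb{E}}
\def\eps{\varepsilon}

\title{Deciding isomorphism of linear representations\\ in time $N^{o(\log N)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Under mild conditions, two linear representations are isomorphic precisely when their point sets at infinity are projectively equivalent. We show that, for fixed $q$ and every $\eps>0$, the equivalence of two arbitrary point sets of $\PG(n,q)$ can be decided in time $O(q^{\eps n^2})$. More generally, we solve the set transporter problem for every linear group within this bound. The proof rests on a dichotomy: a structure on a classical geometry either has very many symmetries, or allows us to shrink the group at a cost far below the index.

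In the last part, we deduce algorithms for linear representations, for affine equivalence of Boolean functions, and for isomorphism of arbitrary $p$-groups.
\end{abstract}

\section{Introduction}

Every classification of point sets in a finite projective space runs into the following question.
\begin{itemize}
\item[(Q)] Given point sets $\K$ and $\K'$ of $\PG(n,q)$, how fast can one decide whether a collineation maps $\K$ onto $\K'$?
\end{itemize}
It is the computational form of the isomorphism problem for the following geometries.

\begin{definition}
Let $\K$ be a point set of a hyperplane $H_\infty$ of $\PG(n+1,q)$. The \emph{linear representation} $T_n^*(\K)$ consists of the $N=q^{n+1}$ points outside $H_\infty$ and the lines that meet $H_\infty$ in a single point, belonging to $\K$.
\end{definition}

Cara, Rottey and Van de Voorde \cite{CRV} proved that, under two weak conditions, every isomorphism between linear representations comes from a collineation; see also \cite{DRV}. They proposed to answer (Q) in practice by comparing incidence graphs. In the worst case, however, the known bound for graph isomorphism \cite{Babai} does not improve on trying all $q^{n^2+O(n)}$ collineations. To our knowledge, every bound proved so far for arbitrary point sets and fixed $q$ has the form $q^{cn^2}$ with $c>0$. We remove this barrier (Corollary \ref{main}).

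\begin{rtheorem}
For every $\eps>0$ there is a deterministic algorithm which, given any two point sets $\K,\K'$ of $\PG(n,q)$, computes the coset of all collineations mapping $\K$ onto $\K'$ in time $O(N^{\eps\log N})$, where $N=q^{n+1}$. In particular, for fixed $q$ and every $\eps>0$, time $O(q^{\eps n^2})$ suffices.
\end{rtheorem}

Sets with at most a constant times $n$ points can be handled by the code equivalence algorithm of \cite{BCGQ}. Li and Qiao \cite{LQ} adapted Luks's dynamic programming \cite{Luks99} to subspaces, which gives the exponent $n^2/4$ for spaces of alternating matrices. For trilinear forms in odd characteristic, Sun \cite{Sun} obtained a subquadratic exponent, and it was improved to about $n^{3/2}$ in \cite{IMQSZ}. Those results are quantitatively stronger than ours where they apply. They rely on the theory of matrix spaces, whereas a point set may be very sparse or have an equation of very high degree.

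Our recursion on cosets is that of Luks \cite{Luks82}, and our dichotomy is modelled on Babai's Split-or-Johnson theorem \cite{Babai}, with classical groups in the role of symmetric groups. The use of algebraic closure and of dimension is inspired by the work of Cherlin and Hrushovski \cite{CH}.

In Section \ref{sec2} we reduce to products of classical groups. Section \ref{sec3} gives three ways to shrink such a group, and Section \ref{sec4} shows that a structure to which none of them applies is almost invariant. In Section \ref{sec5} we deal with the unipotent radical and assemble the algorithm. The applications are in Section \ref{sec6}.

\section{A normal form for linear groups}\label{sec2}

In Sections \ref{sec2}--\ref{sec5}, the prime $p$ and $0<\eps<1$ are fixed, $V=\F_p^n$, and $n$ is sufficiently large. Dimensions are over $\F_p$ unless stated otherwise. \emph{Bounded} means bounded independently of $n$, and $C,c$ denote positive constants that may change from line to line. \emph{Quickly} means in time $O(p^{c_0\eps n^2})$ for an absolute constant $c_0$. Groups are given by generators and treated as permutation groups on vectors, so the usual polynomial-time algorithms \cite{Seress} take time $p^{O(n)}$. We write $G_{(P)}$ for a pointwise stabiliser.

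By a \emph{classical group} we mean a group $\mathrm{SL}$, $\mathrm{SU}$, $\mathrm{Sp}$ or $\Omega$ acting irreducibly on its natural module, viewed over $\F_p$. Put $\kappa=\eps^2/2$.

\begin{definition}
Let $G\leq\GL(V)$, and let $U$ be the kernel of its action on the composition factors of $V$. We call $G$ \emph{reduced} if $\Omega=G/U$ is a direct product of classical groups, over fields of degree at most $2/\eps$ and with natural modules $Q_i$ of dimension at least $\kappa n$, and every non-trivial composition factor of $V$ is some $Q_i$ or $Q_i^*$.
\end{definition}

Let $w(G)$ be the total dimension of the non-trivial composition factors of $V$.

\begin{lemma}\label{normal}
In any $G\leq \GL(V)$ we can quickly find a reduced subgroup $G_0$ of index at most $Cp^{\eps n(w(G)-w(G_0))}$.
\end{lemma}
\begin{proof}
Let $W$ be a composition factor of dimension $m$, and $H$ the group induced on it. Call $W$ \emph{small} if $|H|\leq p^{\eps mn}$. Suppose that $W$ is not small, so that $m>\eps n$. Let $N$ be a normal subgroup of $H$ of bounded index. Then $W$ is a sum of $s$ conjugate irreducible $N$-modules, with endomorphism fields of degree $e$, and $|N|\leq p^{m^2/se}$ gives $se\leq2/\eps$.

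Apply Aschbacher's theorem \cite{Asch} to the group induced by $N$ on one constituent. Its order is at least $p^{cn^2}$. In the imprimitive, extension field, tensor product and subfield cases, this forces the number of summands, the degree, or the dimension of the smaller tensor factor to be bounded. Then a normal subgroup of $H$ of bounded index has a larger value of $s$ or of $se$, which can happen only boundedly often. Extraspecial normalisers, tensor-induced groups and, by Liebeck's bound \cite{Liebeck}, the remaining almost simple groups have order $p^{O(n\log n)}$. So we end with a group containing a classical group as a normal subgroup of bounded index.

Hence $H$ has a perfect normal subgroup $N_W$ of bounded index which induces a classical group on each of its constituents. If $\ell\ne p$ is a fixed prime exceeding the index, then $N_W$ is generated by the elements $h\in H$ of order $\ell$ for which $h-1$ has suitably bounded rank. We can therefore find it in time $p^{O(n)}$.

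Let $G_1$ consist of the elements that act trivially on each small factor and within $N_W$ on every other factor $W$. As $G_1$ is normal in $G$, on each of the above constituents it induces the classical group or a central subgroup. The derived group of its image on the factors thus has bounded index, and is a product of diagonal copies of classical groups. In large dimension, twisting a natural module by an automorphism gives the same $\F_p$-module or its dual. So the preimage $G_0$ of this derived group is reduced. The small factors have become trivial, which gives the bound on the index.
\end{proof}

Now let $G$ be reduced. The modules $Q_i$ and $Q_i^*$ are called the \emph{sorts}. Their direct sum $Y$ carries the non-degenerate invariant symmetric form that pairs each sort with its dual. The algebra $\E=\mathrm{End}_\Omega(Y)$ has bounded size and is closed under adjoints. Its non-zero maps between two sorts are invertible, and its maps from a sort $Q$ to itself form the field $F$ of $Q$. An \emph{$\E$-space} is an $\E$-invariant subspace of $Y$.

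Let $\widehat\Omega$ be the group of isometries of $Y$ commuting with $\E$. Then $[\widehat\Omega:\Omega]\leq p^{O(n)}$. If $p=2$, let $\Omega^\circ$ be obtained by replacing each symplectic factor of $\Omega$ by a fixed orthogonal subgroup; otherwise let $\Omega^\circ=\Omega$. It has index at most $p^{2n}$ and the same algebra $\E$.

A \emph{block} is a non-degenerate $\E$-space $Z$ that meets each sort in $F$-dimension $0$ or at least $10$. It is \emph{basic} if these dimensions are at most $20$. Put $\Omega[Z]=\Omega_{(Z^\perp)}$. A module has \emph{level at most $D$} if it is a section of $Y^{\otimes d}$ for some $d\leq D$. We use the following facts, which also hold for $\Omega^\circ$. The first two come from Witt's theorem and the basic structure of classical groups \cite{KL}.
\begin{itemize}
\item[(F1)] If $P$ is an $\E$-space with $\dim P\leq\kappa n/4$ and $x\in Q\setminus P$, then the $\Omega_{(P)}$-orbit of $x$ has at least $p^{\dim Q-\dim P-C}$ elements.
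\item[(F2)] An $\E$-space of bounded dimension lies in a block of bounded dimension. A block $Z$ is an orthogonal sum of basic blocks. The group $\Omega[Z]$ is perfect, is generated by its $p'$-elements, and is generated by the groups of the basic blocks in $Z$. Its orbits on the non-zero vectors of $Z\cap Q$ are the common level sets of the invariant quadratic forms.
\item[(F3)] If $Z_0,\dots,Z_D$ are pairwise orthogonal blocks and $g_i\in\Omega[Z_i]$, then $\prod(g_i-1)$ annihilates every module of level at most $D$.
\end{itemize}
For (F3), split $Y$ into the $Z_i$ and their orthogonal complement. A tensor with at most $D$ factors from these summands misses some $Z_i$.

Functions on a vector space over $\F_p$ are identified with reduced polynomials. We will need to know that very symmetric functions avoid the middle degrees.

\begin{lemma}\label{gap}
Let $Z$ be a block of bounded dimension, $Q$ a sort, and $t=(p-1)\dim Q$. Suppose that $f:Q\to\F_p$ is annihilated by $(g_1-1)(g_2-1)(g_3-1)$ whenever $g_i$ is a $p'$-element of $\Omega^\circ[Z_i]$, for pairwise orthogonal blocks $Z_1,Z_2,Z_3\leq Z^\perp$. Then $\deg f\leq D$ or $\deg f>t-D$, where $D$ is bounded in terms of $\dim Z$.
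\end{lemma}
\begin{proof}
By (F2), $I_1I_2I_3f=0$, where $I_i$ is the augmentation ideal of $\Omega^\circ[Z_i]$. Also, away from $0$, the indicator of an orbit of $\Omega^\circ[Z_i]$ on $Z_i\cap Q$ is a polynomial of degree at most some bounded $D_0$.

Split $Z^\perp$ into basic blocks and choose coordinates on $Q$ accordingly. Let $\prod x_b^{a_b}$ be a monomial of top degree in $f$. Taking $a_b$ differences in direction $b$, for all $b$, turns $f$ into a non-zero constant.

Suppose that $D<\deg f\leq t-D$ with $D$ large. Then many basic blocks contain a positive exponent, and many contain an exponent less than $p-1$. So we can form three orthogonal blocks $Z_i$, each having total exponent greater than $D_0$ and containing an exponent $a_b<p-1$. Evaluate the differences at a point where these three coordinates $x_b$ equal $1$. The resulting functional is a tensor product, and its factor on $Z_i\cap Q$ is supported away from $0$ and kills all polynomials of degree at most $D_0$. The coefficients of this factor sum to zero on each orbit, so it lies in $I_i\,\F_p[Z_i\cap Q]$. The functional therefore kills $f$, a contradiction.
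\end{proof}

\section{Three ways to shrink a classical group}\label{sec3}

In this section and the next we assume that $\Omega=\Omega^\circ$. Let $X$ be the disjoint union of the sorts, let $a,K$ be bounded positive integers, and let $\rho$ be a colouring of $X^a$.

\begin{definition}
A \emph{reduction} for $\rho$ is a subgroup $\Delta\leq\Omega$ of index at least $p^{Kn}$ with the following property. Given any colouring $\rho'$, we can quickly list at most $[\Omega:\Delta]^{\eps/2}$ left cosets of $\Delta$ that cover all $g\in\Omega$ with $g\rho=\rho'$.
\end{definition}

We view $X$ as a relational structure. The relations are the sorts, their additions, the maps in $\E$ between sorts, the level sets of the pairing and of the invariant quadratic forms, and the colours of $\rho$. Let $k=\lfloor\eps n\rfloor$. Two tuples of length at most $k$ have the same \emph{type} if they satisfy the same first-order formulas with $k$ variables and counting quantifiers. The Weisfeiler--Leman algorithm computes the types, for $\rho$ and $\rho'$ simultaneously, in time $|X|^{O(k)}$ \cite{CFI}, hence quickly. An element of $\Omega$ mapping $\rho$ to $\rho'$ preserves types.

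Given a tuple $\bar a$ of \emph{parameters}, a \emph{type over $\bar a$} is a non-empty set consisting of all $\bar x$ for which $(\bar a,\bar x)$ has a prescribed type. A union of such sets is \emph{definable} over $\bar a$. The number of extensions of a tuple to one of prescribed type depends only on its type. Definable sets are closed under Boolean operations, projections, sums and counting conditions with arbitrary thresholds. Since variables can be reused, they are also closed under taking spans. Parameter tuples will have length at most $\tau n$, for a sufficiently small constant $\tau>0$ independent of $a$ and $K$.

Put $\sigma=\eps\kappa/8$. Call $x\in X$ \emph{algebraic} over $\bar a$ if its type over $\bar a$ has at most $p^{\sigma n}$ elements. These elements span an $\E$-space, denoted by $\acl(\bar a)$.

\begin{lemma}\label{red1}
There is a constant $C_1$, independent of $a,K,\tau$, such that we can quickly find a reduction unless every $\bar a$ of length $j\leq\tau n$ satisfies
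\[\dim\acl(\bar a)\leq C_1(j+K).\tag{N1}\]
\end{lemma}
\begin{proof}
If (N1) fails, some sort contains $i=\lceil(j+K)/\sigma\rceil$ algebraic elements that are independent over $F$. The type of this tuple $\bar x$, without parameters, has at most $p^{jn+i\sigma n}\leq p^{i\eps\kappa n/4}$ elements. By (F1), its $\Omega$-orbit has at least $p^{i\kappa n/2}\geq p^{Kn}$ elements. Let $\Delta$ be the stabiliser of $\bar x$. Each tuple of the same type for $\rho'$ gives at most one coset. If the numbers of such tuples for $\rho$ and $\rho'$ differ, no coset is needed.
\end{proof}

From now on we assume (N1) and write $A=\acl(\bar a)$. We choose $\tau$ so that $\dim A\leq\sigma n/10$. A definable subset of a sort $Q$ with at most $p^{\sigma n}$ elements lies in $A$. By taking annihilators, a definable subspace of codimension at most $\sigma n$ contains $Q\cap A^\perp$. We call a subspace of $Q$ \emph{trivial} if it lies in $A$ or contains $Q\cap A^\perp$. In the next two proofs it suffices to compute cosets in $\widehat\Omega$, because we can then intersect with its subgroup $\Omega$ of index $p^{O(n)}$.

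\begin{lemma}\label{red2}
We can quickly find a reduction unless, for every $\bar a$, all definable $F$-subspaces of the sorts are trivial.
\end{lemma}
\begin{proof}
A non-trivial one contains a type outside $A$. The $F$-span $H$ of this type has dimension and codimension greater than $\sigma n$, and we can search for such types. Let $\Delta$ be the stabiliser of $H$, and let $m=\dim Q$. Take $i=\lfloor cn\rfloor$ vectors of $H$, independent over $F$. By (F1) this tuple has at least $p^{i(m-Ci)}$ images under $\Omega$, and at most $p^{i(m-\sigma n)}$ of them lie in $H$. So $[\Omega:\Delta]\geq p^{cn^2}$, with $c$ independent of $\tau$.

There are at most $p^{\tau n^2}$ candidates for the image of $\bar a$, and each determines the image of $H$. By Witt's theorem, the elements of $\widehat\Omega$ mapping one $F$-subspace to another are found by putting the restricted forms in normal form. For small $\tau$ this is a reduction.
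\end{proof}

Assume the conclusion of Lemma \ref{red2} as well. The module $Y_A=A^\perp/(A\cap A^\perp)$ is non-degenerate; denote its sorts by $Q_A$. Let $R\leq Q\times Q'$ be a definable subspace whose projection to $Q$ has codimension at most $\sigma n/2$, and which meets $0\times Q'$ inside $A$. Then $R$ induces a linear map $\alpha:Q_A\to Q'_A$. Indeed, the elements that $R$ sends into $A+A^\perp$ form a definable subspace of codimension at most $\sigma n$, and the image of $A$ is definable of dimension at most $2\dim A$.

We call $R$ \emph{exceptional} if it is a sum of at most $2/\eps$ spans of types, $\alpha$ is not induced by $\E$, and either $Q=Q'$ or $\alpha$ is bijective.

\begin{lemma}\label{red3}
We can quickly find a reduction unless no $\bar a$ has an exceptional subspace.
\end{lemma}
\begin{proof}
We can search through all candidates for $R$. Given an exceptional one, let $\Delta$ consist of the elements of $\Omega_{(A)}$ that commute with $\alpha$.

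For $e\in\E$, the image of $\alpha-e$ is definable and non-zero, so it has dimension at least $\sigma n/2$. Hence, for $i=\lfloor cn\rfloor$, we can choose $x_1,y_1,\dots,x_i,y_i\in A^\perp$, with $y_l$ representing $\alpha x_l$, each outside the $\E$-space generated by $A$ and its predecessors. At each step we only have to avoid boundedly many subspaces of large codimension. By (F1), the pointwise stabiliser of $A$ and the $x_l$ gives at least $p^{i\kappa n/2}$ images of $(y_l)$. Its elements in $\Delta$ fix each $y_l$ modulo $A$. So $[\Omega:\Delta]\geq p^{cn^2}$, with $c$ independent of $\tau$.

Enumerate the images of $\bar a$ and of a basis of $A$, preserving the type. There are at most $p^{C\tau n^2}$ of them. Each determines a map $\alpha'$, and hence at most one coset of $\Delta$. An $\E$-linear isometry of $Y_A$ lifts to one of $Y$ fixing $A$ pointwise: use a complement of $A\cap A^\perp$ in $A^\perp$. So it remains to compute the $\E$-linear isometries of $Y_A$ that carry $\alpha$ to $\alpha'$.

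Let $\R$ be the algebra generated by $\E$, $\alpha$ and its adjoint, together with their inverses if $Q\neq Q'$. All its elements are definable. Consider the algebra of those that map a given sort of $Y_A$ to itself. Its radical has as image a proper definable $F$-subspace, which is zero by Lemma \ref{red2}. Sorts joined by a non-zero element of $\R$ are joined by an invertible one, so $\R$ is semisimple.

Find an $\R$-module isomorphism between the two instances, if there is one, and use it to pull back the second form. We now have two forms on one semisimple module, inducing the same involution on $\R$. By Hermitian Morita theory \cite[Chapter 7]{Scharlau}, they correspond to reflexive sesquilinear forms on, or pairings between, the multiplicity spaces, which are vector spaces over finite fields. Gram--Schmidt normal forms decide their equivalence and give generators of their isometry groups. (This is the semisimple step in \cite{BW}, and it works in every characteristic.)
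\end{proof}

\begin{lemma}\label{subspaces}
If Lemmas \ref{red1}--\ref{red3} give no reduction, then the following hold for every $\bar a$.
\begin{itemize}
\item[(N2)] Every definable subspace of a sort is trivial.
\item[(N3)] Let $R\leq Q\times Q'$ be a definable subspace that meets $0\times Q'$ inside $A$ and whose projection to $Q$ is not in $A$. Then there is $e\in\E$ with $y-ex\in A$ for all $(x,y)\in R$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $H\leq Q$ be definable, not in $A$, and of minimal dimension. It is spanned by a type, and its proper definable subspaces lie in $A$. The same holds for $\lambda H$, $\lambda\in F^*$. By Lemma \ref{red2}, $FH$ contains $Q\cap A^\perp$. Choose $\lambda_1=1,\dots,\lambda_s$ with $s$ minimal such that $\sum\lambda_iH=FH$ modulo $A$. This sum is direct modulo $A$. If $s\geq2$, then $\{(\sum\lambda_ih_i,h_1):h_i\in H\}$ induces a non-zero singular map and is exceptional. So $s=1$ and $H$ has codimension at most $2\dim A$. By minimality, (N2) follows.

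For (N3), take the span of a type of pairs $(x,y)\in R$ with $x\notin A$. By (N2) it induces a map $\alpha$, which is zero or bijective. As the span is not exceptional, $\alpha$ is induced by some $e\in\E$. Then $\{y-ex:(x,y)\in R\}$ is definable of dimension at most $2\dim A$, so it lies in $A$.
\end{proof}

\section{Colourings without a reduction}\label{sec4}

We now show that (N1)--(N3) force $\rho$ to be almost invariant. We work with a sequence of examples satisfying them, with $n\to\infty$, and pass to subsequences freely. We write $x\ll y$ for $x\leq Cy$, and $x\asymp y$ if also $y\ll x$. A subset is \emph{dense} if its proportion is bounded away from $0$, and \emph{almost all} means all but a proportion $o(1)$.

The energy $E(R)$ is the number of solutions of $x_1-x_2=x_3-x_4$ in $R$. We use two results from additive combinatorics.
\begin{itemize}
\item Ruzsa's theorem \cite{Ruzsa}: if $T\subseteq\F_p^m$ and $|T+T|\ll|T|$ or $|T-T|\ll|T|$, then the span of $T$ has size $\ll|T|$.
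\item The inverse theorem for the Gowers $U^3$ norm \cite{GT,Sam,GGMT}: if $f:\F_p^m\to[-1,1]$ and $\|f\|_{U^3}\gg1$, then $|\Ex f\zeta^P|\gg1$ for some polynomial $P$ of degree at most $2$, where $\zeta=e^{2\pi i/p}$.
\end{itemize}
The first lemma is Gowers's proof of the Balog--Szemer\'edi theorem \cite{Gowers}, repeated to show that it is definable.

\begin{lemma}\label{bsg}
If $R\subseteq Q\times Q'$ is definable over $\bar a$ and $E(R)\geq c|R|^3$, then $R$ has a dense subset $R'$, definable with two more parameters, such that $R'-R'$ spans a subspace of size $\ll|R|$.
\end{lemma}
\begin{proof}
Put $R_t=R\cap(R+t)$ and $D=\{t:|R_t|\geq c|R|/20\}$, so that $|D|\ll|R|$. Let $b_t$ count the pairs in $R_t$ whose difference is not in $D$. Then $\sum b_t\leq c|R|^3/20$, while $\sum|R_t|^2=E(R)$ and $\sum|R_t|=|R|^2$. So some $t$ has $|R_t|\geq c|R|/2$ and $b_t\leq|R_t|^2/10$. Let $R'$ consist of the $x\in R_t$ with $x-y\in D$ for at least two thirds of the $y\in R_t$. Then $|R'|\geq|R_t|/2$, and each element of $R'-R'$ is a difference of two elements of $D$ in at least $|R_t|/3$ ways. Hence $|R'-R'|\ll|R|$, and Ruzsa's theorem applies.
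\end{proof}

Call a tuple of length at most $\tau n/2$ \emph{stable} if there is a constant $C$ such that, for each fixed $i$, adding $i$ parameters raises the dimension of $\acl$ by at most $C(i+1)$. Tuples of bounded length are stable by (N1).

\begin{lemma}\label{linear}
Let $\bar a$ be stable and let $H\leq Q$ be a definable subspace, not contained in $A$. Then $\acl(\bar a,v)=A+\E v$ for almost all $v\in H$.
\end{lemma}
\begin{proof}
Otherwise, for some sort $Q'$, the definable set
\[R=\{(v,y)\in H\times Q': y\in\acl(\bar a,v)\setminus(A+\E v)\}\]
projects onto a subset $T$ of $H$ of density $\delta\gg1$. Put $A'=A\cap Q'$. By stability, $|R|\asymp|H||A'|$. Choose $\phi:H\to Q'/A'$ with $\{v\}\times\phi(v)\subseteq R$ for $v\in T$, and $\phi=0$ elsewhere.

Take $v_1,\dots,v_r,w_1,\dots,w_r$ at random in $H$. The $r^2$ values $\phi(v_i+w_j)$ are algebraic over $\bar a$ and these vectors, so they span a space of dimension at most $C(2r+1)$. At most that many lie outside the span of the others. Fix $r$ large. By symmetry, with probability at least $\delta/2$ we have $v_1+w_1\in T$ and $\phi(v_1+w_1)$ is a linear combination of the other values. Fix the coefficients and all vectors except $v_1,w_1$. Each of the other values depends on at most one of these two. So there are maps $\phi_1,\phi_2$ with
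\[v+w\in T,\qquad\phi(v+w)=\phi_1(v)+\phi_2(w)\]
for a dense set of pairs $(v,w)$. Two applications of Cauchy--Schwarz show that the graph of $\phi$ on $T$ has energy $\gg|H|^3$. Hence $E(R)\gg|R|^3$.

Let $R'$ be given by Lemma \ref{bsg}, with parameters $\bar b$. The span of $R'-R'$ has a projection of size $\gg|H|>p^{\sigma n}$, so it meets $0\times Q'$ in $\ll|A'|$ elements. By (N3) over $(\bar a,\bar b)$, there is $e\in\E$ such that $y-ev$ is constant on $R'$ modulo $\acl(\bar a,\bar b)$. By stability there is then a $y_0$ with $(v,ev+y_0)\in R$ for a dense set of $v\in H$. So $y_0\in\acl(\bar a,v)$ for all these $v$. The elements of $Q'$ that are algebraic over at least this many $v$ form a set of size $\ll|A'|$, definable over $\bar a$. Thus $y_0\in A$, contradicting the definition of $R$.
\end{proof}

\begin{lemma}\label{dense}
There are constants $L,C$ such that, for $\bar a$ of length $j\leq\tau n$, every type $S\subseteq Q\setminus A$ over $\bar a$ satisfies $|S|\geq p^{-Lj-C}|Q|$.
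\end{lemma}
\begin{proof}
Let $L=3C_1+6/\tau$, and choose $\bar a$ and $S$ so as to maximise
\[\psi=\log_p(|Q|/|S|)+\dim A-Lj.\]
It suffices to bound $\psi$. As $\psi\geq0$, we have $j\leq\tau n/2$. Add a bounded number $i$ of parameters. Since $|S|>p^{\sigma n}$, the set $S$ still contains non-algebraic types. By maximality, each of them has at least $p^{-Li}|S|$ elements, and $\dim\acl$ has grown by at most $Li$. In particular, $\bar a$ is stable.

Let $\bar S$ be the image of $S$ in $Q/(A\cap Q)$. All its points have equally many preimages in $S$, and $|\bar S|\geq p^{\sigma n/2}$. Call a set in the quotient definable if its preimage is. We have shown:
\begin{itemize}
\item[($*$)] a subset of $\bar S$ that is definable with boundedly many extra parameters has bounded size or is dense in $\bar S$.
\end{itemize}
It follows by induction on $\ell$ that every non-empty definable subset of $\bar S^\ell$ has size $\asymp|\bar S|^d$ for an integer $d$: split it according to the size of the fibres in the last coordinate. The constants depend only on $\ell$ and on the number of extra parameters. Now split the $\ell$-fold sumset $\ell\bar S$ according to the exponent of the fibres of $\bar S^\ell\to\ell\bar S$. This gives $|\ell\bar S|\asymp|\bar S|^{d_\ell}$ with integers $d_\ell$. They are non-decreasing and at most $2/\sigma$, so $d_{2\ell}=d_\ell$ for some bounded $\ell$. By Ruzsa's theorem, $\ell\bar S$ is dense in the span $\bar H$ of $\bar S$.

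Take the least $\ell$ for which $\ell\bar S$ is dense in $\bar H$, and suppose that $\ell>1$. The sets $\Phi_v=\{x\in\bar S:v-x\in(\ell-1)\bar S\}$ have total size $o(|\bar S||\bar H|)$. By ($*$), almost all of them have bounded size, and so consist of elements algebraic over $\bar a$ and $v$. By Lemma \ref{linear}, $\Phi_v\subseteq F^*v$ for almost all $v\in\bar H$. Hence almost all of $\ell\bar S$ lies in $F^*\bar S$, and $\bar S$ is dense in $\bar H$ after all.

So $|S|\gg|\bar H|$. By (N2), $|\bar H|\geq|Q|/|A|^2$. Therefore $\psi\leq3\dim A-Lj+O(1)$, which is bounded by (N1).
\end{proof}

\begin{theorem}\label{dichotomy}
Let $a,K$ be bounded and $n$ sufficiently large. We can quickly find a reduction for $\rho$, unless $\rho$ is fixed by $\Omega_{(P)}$ for an $\E$-space $P$ of dimension at most $C_1K$.
\end{theorem}
\begin{proof}
Suppose that we have a sequence of counterexamples. They satisfy (N1)--(N3). Put $P=\acl(\emptyset)$. Over a tuple $\bar a$ of bounded length, every type outside $A$ is dense by Lemma \ref{dense}. So Lemma \ref{linear} holds for one, and hence for all, of its elements. This gives
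\begin{equation}\label{closure}
\acl(\bar a,v)=\acl(\bar a)+\E v\quad\text{for all }v\in X,
\end{equation}
the case $v\in A$ being clear.

Let $\bar a$ have bounded length and contain a basis of $P$, so that $A=\E\bar a$. A \emph{cell} is a class of vectors of $Q\setminus A$ that have the same pairings with $A$ and the same values under the invariant quadratic forms. We claim that each cell is a single type over $\bar a$.

Otherwise a cell $O$ properly contains a type $S$. By Lemma \ref{dense}, $\theta=|S|/|O|$ is bounded away from $0$ and $1$. Put $f=1_S-\theta1_O$. Then
\begin{equation}\label{orth}
\Ex f\zeta^{\mathcal Q+\lambda}=0\quad\text{for every invariant quadratic form $\mathcal Q$ and every }\lambda\in A\cap Q^*.
\end{equation}

\emph{Case 1: $\|f\|_{U^3}\gg1$.} Then $f$ correlates with $\zeta^{P_0}$ for a quadratic polynomial $P_0$, with polar map $B:Q\to Q^*$. Squaring the correlation shows that, for a dense set of $h$, the function $x\mapsto f(x+h)f(x)$ has a large Fourier coefficient at $Bh$. By Parseval's identity, the large coefficients form a set of bounded size. This set is definable over $(\bar a,h)$, so $Bh\in A+\E h$ by \eqref{closure}. It follows that $B-e$ has bounded rank for some $e\in\E$.

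Then $e$ differs from its adjoint by a map of bounded rank, so $e$ is symmetric. Since $\Omega=\Omega^\circ$, it is the polar map of an invariant quadratic form $\mathcal Q$. Now $P_0-\mathcal Q$ is a linear form plus a function of boundedly many linear forms. Hence $f\zeta^{\mathcal Q}$ has a large Fourier coefficient. By Parseval again it occurs at an element of $A$, contradicting \eqref{orth}.

\emph{Case 2: $\|f\|_{U^3}=o(1)$.} Fix $r$. For $\bar v,\bar w\in Q^r$, let $\pi_S(\bar v,\bar w)$ be the density of the set of $x$ with $x+v_i+w_j\in S$ for all $i,j$, and define $\pi_O$ likewise. By telescoping, $\pi_S-\theta^{r^2}\pi_O$ is a sum of $r^2$ averages over $x$ of bounded products, each containing a factor $f(x+v_i+w_j)$. In the mean square of such an average, every other factor omits one of the variables $x,v_i,w_j$. Three applications of Cauchy--Schwarz bound it by $\|f\|_{U^3}$. So $\pi_S\leq\theta^{r^2}+o(1)$ for almost all $(\bar v,\bar w)$.

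On the other hand, H\"older's inequality gives $\Ex\pi_S\geq(|S|/|Q|)^{r^2}\gg1$. So for some $(\bar v,\bar w)$ we have $1\ll\pi_S\leq2\theta^{r^2}$. The corresponding set is definable with $2r$ extra parameters and is too large to be algebraic. By Lemma \ref{dense}, its density is at least $cp^{-2Lr}$, with $c$ independent of $r$. For large $r$ this is a contradiction, and the claim is proved.

Finally, let $g\in\Omega_{(P)}$ and let $\bar z$ be a basis of $P$. We show by induction on the length of $\bar x$ that $(\bar z,\bar x)$ and $(\bar z,g\bar x)$ have the same type. Given one more element $y$, choose $y'$ such that $(\bar z,g\bar x,y')$ has the type of $(\bar z,\bar x,y)$. If $y\in\E(\bar z,\bar x)$, then $y'=gy$. Otherwise $y'$ and $gy$ lie in the same cell over $(\bar z,g\bar x)$, and the claim applies. Hence $g$ fixes $\rho$, a contradiction.
\end{proof}

\section{The transporter problem for linear groups}\label{sec5}

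Let $G$ be reduced, with composition series $0=V_0<\dots<V_s=V$. Given $f,f'$ in the module $\Fun(V)$ of functions $V\to\F_p$, we want $\Iso_G(f,f')=\{g\in G:gf=f'\}$. We say that we \emph{make progress} if we either compute this set, or cover it by at most $[G:G_1]^\eps$ cosets of a subgroup $G_1$ whose image in $\Omega$ is proper.

\begin{lemma}\label{family}
Let $a$ be bounded. Suppose that we have families $\FF,\FF'$ of at most $p^{an}$ colourings of $X^a$, and that every element of $\Iso_G(f,f')$ maps $\FF$ onto $\FF'$. Then we can quickly make progress, unless each member of $\FF$ is fixed by $\Omega^\circ_{(Z)}$ for some block $Z$ of dimension bounded in terms of $a$.
\end{lemma}
\begin{proof}
Apply Theorem \ref{dichotomy} to $\Omega^\circ$ and each $\rho\in\FF$, with $K\geq2(a+2)/\eps$. If we obtain a reduction $\Delta$, use it for every member of $\FF'$ and every coset of $\Omega^\circ$. This gives at most $p^{(a+2)n}[\Omega^\circ:\Delta]^{\eps/2}\leq[\Omega:\Delta]^\eps$ cosets.
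\end{proof}

We descend through a chain of submodules of $\Fun(V)$. We are \emph{settled modulo $M$} if $gf\equiv f\equiv f'\pmod M$ for all $g\in G$. For a smaller submodule $M'$, the \emph{layer} $M/M'$ then contains $f'-f$ and the values of the cocycle $\delta(g)=gf-f$. To \emph{pass} the layer is to make progress or to become settled modulo $M'$. In doing so we may replace $f'$ by an image under $G$, and $G$ by a subgroup that still maps onto $\Omega$, provided that no isomorphism is lost.

\begin{lemma}\label{small}
A layer $B$ that is an $\Omega$-module of bounded level can be passed quickly.
\end{lemma}
\begin{proof}
The restriction of $\delta$ to $U$ is a homomorphism, and its image $N$ is a submodule of $B$. If $N=B$, then $U$ is transitive on $f+B$. By linear algebra we move $f'$ to $f$ and replace $G$ by the stabiliser of $f$, both modulo $M'$. The stabiliser still maps onto $\Omega$.

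Suppose that $N\neq B$. Take the largest $j$ for which there are pairwise orthogonal basic blocks $Z_i$ and elements $g_i\in\Omega[Z_i]$ such that $\prod_{i\leq j}(g_i-1)$ does not annihilate $(B/N)^*$. By (F3), $j$ is bounded. A non-zero functional $\beta$ in the image is fixed by the group of every basic block orthogonal to $Z=\sum Z_i$, and hence by $\Omega_{(Z)}$. Such a pair $(Z,\beta)$ can be found by searching through blocks of bounded dimension.

The group $\Omega$ acts on the affine space $(f+B)/N$. Let $\tilde\beta$ be an affine function on it with linear part $\beta$. As $\Omega_{(Z)}$ is perfect, it fixes $\tilde\beta$. Choose a basis $\bar z$ of $Z$ in the sorts. Give the tuple $g\bar z$ the colour $\tilde\beta(g^{-1}f)$, and give all other tuples one extra colour. This defines a colouring $\rho_f$ that depends equivariantly on $f$.

By Lemma \ref{family}, we make progress or $\rho_f$ has an orbit of size $p^{O(n)}$. In the latter case, enumerate the orbit. If $\rho_{f'}$ is not in it, there is no isomorphism. If the stabiliser is proper, one coset suffices and we make progress. Otherwise all $g\beta$ vanish on $\delta(G)$ and on $f'-f$. We then replace $B$ by their common kernel, a proper submodule containing $N$, and repeat.
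\end{proof}

The large layers require some information on point stabilisers.

\begin{lemma}\label{stab}
For $u\in V/V_i$, the image of $G_u$ in $\Omega$ contains $\Omega^\circ_{(Z)}$ for a block $Z$ of bounded dimension.
\end{lemma}
\begin{proof}
Suppose that $H\leq G$ fixes $u$ modulo $V_l$ and maps onto $\Omega^\circ_{(Z)}$. It acts affinely on the coset of $V_l/V_{l-1}$ containing $u$. This factor is the sum of a trivial module and at most one natural module for $\Omega^\circ_{(Z)}$. On the trivial part, $H$ acts through an abelian quotient, and the kernel still maps onto the perfect group $\Omega^\circ_{(Z)}$.

On the natural part, $H\cap U$ induces all translations or none. In the first case, the point stabiliser maps onto $\Omega^\circ_{(Z)}$. In the second case there is a fixed point, because in large dimension the natural module of a classical group has $H^1=0$, except for symplectic groups in characteristic $2$ \cite{JP}. We then enlarge $Z$ to contain the vector from this point to $u$. This happens at most $1/\kappa$ times.
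\end{proof}

For a composition factor $W$, put $t=(p-1)\dim W$, and let $E_d(W)$ be the space of functions of degree at most $d$ modulo those of smaller degree. Multiplication gives $E_{t-d}(W)\cong E_d(W)^*$. Call an $\Omega$-module $B$ \emph{admissible} if it is a tensor product of boundedly many modules $E_d(Q)$ and $E_d(Q)^*$, with $d$ bounded. Such a module has bounded level. Its dual is spanned by tensor products of monomials in linear forms and of iterated differences. These form an invariant set $\mathcal B$ of size $p^{O(n)}$, and each of them is fixed by $\Omega_{(Z)}$ for a block $Z$ of bounded dimension.

Let $L=\Fun(V/V_{i-1},B)$ be the module of $B$-valued functions, and let $W=V_i/V_{i-1}$. Write $L_d$ for the submodule of functions having degree at most $d$ on each coset of $W$. Then
\begin{equation}\label{layers}
L_d/L_{d-1}\cong\Fun(V/V_i,\,B\otimes E_d(W)).
\end{equation}

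\begin{lemma}\label{middle}
If $B$ is admissible and $W$ is non-trivial, then there is a bounded $D$ such that the layer $L_{t-D}/L_D$ can be passed quickly.
\end{lemma}
\begin{proof}
We regard $\delta$ as a cocycle with values in $L_{t-D}$. For $u\in V/V_{i-1}$ and $\beta\in\mathcal B$, define $\pi=\pi_{u,\beta}:L\to\Fun(W)$ by $(\pi\phi)(x)=\beta(\phi(u+x))$. The group $U_u$ fixes $u+W$ pointwise, so $\pi\delta$ restricts to a homomorphism on $U_u$. Let $N$ be its image.

By Lemma \ref{stab}, some $H\leq G$ fixes $u$ and $\beta$ and maps onto $\Omega^\circ_{(Z)}$, with $\dim Z$ bounded. The cocycle identity gives $\pi\delta(hkh^{-1})=h\,\pi\delta(k)$ for $h\in H$ and $k\in U_u$. So $N$ is an $\Omega^\circ_{(Z)}$-module whose composition factors occur in $U$. They are therefore sections of the modules $\Hom(W',W'')$, for composition factors $W',W''$ of $V$, and these have level at most $2$.

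Three $p'$-elements from orthogonal blocks generate an abelian $p'$-group, which acts semisimply on $N$. By (F3), every element of $N$ thus satisfies the hypothesis of Lemma \ref{gap}. Let $D_1$ be the bound given by that lemma. We will take $D\geq D_1$, so all elements of $N$ have degree at most $D_1$.

Let $\FF$ be the family of all functions on $W$ of the form
\[\partial_{h_0}\cdots\partial_{h_{D_1}}\,\pi_{u,\beta}\,\delta(g).\]
Here $\partial_h$ is the difference operator in direction $h\in W$, and $g\in G$ is any element whose image $\bar g$ lies in the group of a basic block. Suppose that $g'$ has the same image as $g$ and that $g'^{-1}u=g^{-1}u$. Then $g'=kg$ with $k\in U_u$, and $\pi\delta(g')-\pi\delta(g)\in N$. So the function depends only on $u$, $\beta$, the $h_j$, $\bar g$ and $g^{-1}u$. Hence $\FF$ has size $p^{O(n)}$, with a constant independent of $D$, and can be listed. Define $\FF'$ from $f'$ in the same way. Every isomorphism maps $\FF$ onto $\FF'$.

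By Lemmas \ref{family} and \ref{gap}, we make progress unless each member of $\FF$ has degree at most $D_2$ or greater than $t-D_2$, where $D_2$ is bounded independently of $D$. Take $D=D_1+D_2+1$. The second alternative is then impossible, so $\delta(g)\in L_D$ for all the above $g$. They generate $G$, so $G$ fixes $f$ modulo $L_D$. If $f'-f\in L_D$, we have passed the layer. Otherwise there is no isomorphism.
\end{proof}

\begin{theorem}\label{transporter}
For every prime $p$ and every $\eps>0$ there is a deterministic algorithm which, given $G\leq\GL(n,p)$ and two colourings of $\F_p^n$, computes the coset of elements of $G$ mapping the first to the second in time $O(p^{\eps n^2})$.
\end{theorem}
\begin{proof}
Treating the colour classes one after another, we may assume that we are given $f,f'\in\Fun(V)$.

First let $G$ be reduced. We pass a layer $\Fun(V/V_{i-1},B)$, with $B$ admissible, by the following recursion. If $V_{i-1}=V$, use Lemma \ref{small}. If $W=V_i/V_{i-1}$ is trivial, pass the layers \eqref{layers} in order of decreasing $d$; the module $B$ does not change. Otherwise pass the layers \eqref{layers} with $d>t-D$, apply Lemma \ref{middle}, and pass those with $d\leq D$. The new coefficient modules are admissible. They grow only at the non-trivial factors, of which there are at most $1/\kappa$, so all constants remain bounded. There are at most $p^n$ layers at each stage.

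Start with $\Fun(V)$ itself. If we become settled modulo $0$, the current group gives the answer. So for a reduced group we can quickly make progress.

For general $G$, split it into cosets of the subgroup $G_0$ from Lemma \ref{normal}, make progress in each, and recurse using
\[\Iso_G(f,f')=\bigcup_jg_j\,\Iso_{G_1}(f,g_j^{-1}f').\]
The non-empty cosets returned are combined into one in the usual way. A proper subgroup of $\Omega$ has index tending to infinity with $n$. Hence the constant $C$ of Lemma \ref{normal} is at most $[G_0:G_1]^\eps$. By induction, the recursion has at most $C|G|^{2\eps}p^{\eps n\,w(G)}\leq Cp^{3\eps n^2}$ leaves. Its depth is at most $n^2\log_2p$, and each node is handled quickly. Rescaling $\eps$, and using exhaustive search for small $n$, completes the proof.
\end{proof}

\section{The isomorphism problem for linear representations}\label{sec6}

We return to $\PG(n,q)$ and put $N=q^{n+1}$. Logarithms are to base $2$.

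\begin{corollary}\label{main}
For every $\eps>0$, the collineations mapping one point set of $\PG(n,q)$ onto another can be computed in time $O(N^{\eps\log N})$.
\end{corollary}
\begin{proof}
If $q\geq2^{2/\eps}$, then $n+1\leq\frac\eps2\log N$ and exhaustive search suffices. For each of the finitely many other values $q=p^h$, apply Theorem \ref{transporter} to $\Gamma\mathrm{L}(n+1,q)\leq\GL(h(n+1),p)$ and the two sets of vectors.
\end{proof}

\begin{corollary}
Let $q>2$. Suppose that no plane meets $\K$ or $\K'$ in exactly two concurrent lines, with or without their common point. Suppose also that $\K$ contains a frame and lies in no proper subgeometry. Then, for every $\eps>0$, all isomorphisms from $T_n^*(\K)$ to $T_n^*(\K')$ can be computed from $\K$ and $\K'$ in time $O(N^{\eps\log N})$.
\end{corollary}
\begin{proof}
Under these hypotheses, the isomorphisms are exactly the maps induced by collineations of $\PG(n+1,q)$ that carry $\K$ to $\K'$ \cite{CRV}. Lift the coset of Corollary \ref{main} and adjoin the perspectivities with axis $H_\infty$.
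\end{proof}

Taking for $G$ the affine group, or a group acting diagonally on several copies of a space, gives the following.

\begin{corollary}
For every $\eps>0$, affine equivalence of Boolean functions in $n$ variables can be decided in time $O(2^{\eps n^2})$. For fixed $q$ and $d$, equivalence of $d$-linear maps on $\F_q^n$ can be decided in time $O(q^{\eps n^2})$.
\end{corollary}

The method also applies to $p$-groups of any class and exponent. For these, the earlier bounds known to us have the form $N^{c\log N}$ \cite{RW}.

\begin{corollary}
For every $\eps>0$, isomorphism of groups of prime power order $N$, given by their multiplication tables, can be decided in time $O(N^{\eps\log N})$.
\end{corollary}
\begin{proof}
For large $p$, enumerate the images of a minimal generating set. So let $p$ be fixed, and let $P_l$ be the terms of the lower exponent-$p$ central series of a group $P$ of order $p^n$. Suppose that we know all isomorphisms $P/P_i\to P'/P'_i$, and use one of them to identify these quotients. Identify also $P_i/P_{i+1}$ with $P'_i/P'_{i+1}$ linearly.

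The group $G=\mathrm{Aut}(P/P_i)\times\GL(P_i/P_{i+1})$ has order at most $p^{n^2}$. It acts on $V=\bigoplus_{l\leq i}P_l/P_{l+1}$, which we pad to dimension $n$ with trivial summands, and the kernel is a $p$-group. It also acts on $M=H^2(P/P_i,P_i/P_{i+1})$. Its elements that extend to the next quotients are those mapping one extension class to the other, and the extensions are found by linear algebra.

By the Lyndon--Hochschild--Serre spectral sequence, the composition factors of $M$ are sections of tensor powers of $V\oplus V^*$ of degree at most $3$. Run the recursion of Theorem \ref{transporter} with these factors, computed as in \cite{Ronyai}, as the layers. Only Lemmas \ref{normal}, \ref{family} and \ref{small} are needed, and they are unaffected by including the kernel on $V$ in $U$.
\end{proof}

\begin{remark}
The results are asymptotic, and the proof gives no useful rate at which $\eps$ may tend to $0$. The classification of finite simple groups enters through Lemma \ref{normal}; Theorem \ref{dichotomy} does not use it. We do not know whether (Q) can be answered in time polynomial in $N$.
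\end{remark}

\end{document}
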